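\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{main}{Main Result}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fl}{\mathfrak l}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Sampling and Volume Computation for Symplectic Quotients in Polynomial Time}
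\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper gives a fully polynomial randomized approximation scheme for the Duistermaat--Heckman density of a unitary representation of any compact connected Lie group, at any rational interior point of the moment polytope. The point is written in binary, so it may be exponentially close to a facet or to a Weyl wall. The same method samples a random unit vector conditioned on a generic value of the moment map, and it places moment polytope membership in RP. The latter settles the randomized form of a conjecture of B\"urgisser, Christandl, Mulmuley and Walter [SIAM Journal on Computing 2017] in all Lie types. We obtain these results by (1) proving a Poincar\'e inequality on symplectic quotients in a local norm that adapts to every scale of degeneracy and (2) computing ellipsoids for that norm from resolvents.
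\end{abstract}

{\small\noindent\textbf{Keywords:} Moment polytope, Duistermaat--Heckman measure, quantum marginal problem, Markov chain, complex Monge--Amp\`ere equation

\noindent\textbf{MSC Class:} 53D20, 68W20, 60J22, 32W20}

\section{Introduction}
Let $K$ be a compact connected Lie group acting unitarily on $V\cong\C^N$, and let $\fp=i\fk$ be the corresponding space of Hermitian operators. The \emph{moment map} $\mu:V\to\fp$ is defined by
\begin{equation}
\ip{\mu(x)}{Y}=x^HYx\qquad(Y\in\fp).
\end{equation}
Each element of $\fp$ is conjugate to one point of a closed Weyl chamber $\fa_+\subseteq\fa$, its \emph{spectrum}. The spectra of $\mu(x)$ over unit vectors $x$ form the \emph{moment polytope} $\cP$ \cite{Kirwan}. If $x$ is uniformly random, the spectrum follows the \emph{Duistermaat--Heckman measure} \cite{DH}, whose density we denote by $F$. Up to the factor $\prod_{\alpha>0}\alpha(p)$ and a constant, $F(p)$ is the volume of the symplectic quotient at $p$, and also the leading coefficient of the corresponding stretched multiplicities in $\mathrm{Sym}(V)$ \cite{GS,CDKW}.

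Two special cases show the scope of these objects. When $K$ is a torus, $F(p)$ is the volume of a slice of a simplex. It is \#P-hard to compute \cite{DF}, but it can be approximated by the algorithm of Dyer, Frieze and Kannan \cite{DFK}. When $K=SU(n)^3$ acts on $(\C^n)^{\otimes3}$, the map $\mu$ records the one-body marginals of a pure state, and $\cP$ is the Kronecker polytope.

Much less is known in the nonabelian case. The exact algorithm for $F$ in \cite{CDKW} is not polynomial when the group grows, and the samplers of \cite{CS,FS} treat special quotients that are toric. B\"urgisser et al.\ \cite{BCMW} proved that membership in $\cP$ is in $\mathrm{NP}\cap\mathrm{coNP}$ and put forward the conjecture that it can be decided in polynomial time. This is known for Horn's problem \cite{KT} and for quivers \cite{VWq}. Scaling algorithms \cite{Scaling,NCO} and the recent mirror descent of Do\u{g}an, Sakabe and Walter \cite{DSW} apply more widely, but reaching accuracy $\varepsilon$ in general costs them a polynomial in $1/\varepsilon$. Exact membership requires exponentially small $\varepsilon$.

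We work directly on the level sets of $\mu$. Near the boundary of $\cP$ these are curved on many scales at once, some exponentially small, which raises two questions:
\begin{enumerate}
\item Is there a notion of step length, long in flat directions and short in curved ones, for which a level set has no bottlenecks?
\item If so, can we compute such steps?
\end{enumerate}
We answer both affirmatively. Roughly, a step $w$ from $v$ is short if $\|kw-w\|\le\|kv-v\|$ for every $k\in K$. Bottlenecks are excluded by solving a complex Monge--Amp\`ere equation whose data is close to constant. To compute steps, we show that whenever a trial ellipsoid is too large, a resolvent supplies a new inequality that halves its volume.

As in \cite{BCMW}, we assume that $\cP$ has full dimension and count $N$ in unary. The input consists of rational matrices for a Chevalley basis and for a basis of the center with integer eigenvalues, a rational invariant inner product on $V$, and a rational point $p\in\fa_+$. Its bit length is $L$. We call $p$ \emph{generic} if it lies on no wall and on no proper affine subspace spanned by weights.

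\begin{main}
There are randomized algorithms for the following tasks.
\begin{enumerate}
\item[(a)] If $p$ is interior to $\cP$, compute $F(p)$ to relative error $\delta$, with probability at least $3/4$, in time $\poly(L,1/\delta)$.
\item[(b)] If $p$ is also generic, output a vector that is within $\varepsilon$, with probability at least $1-\delta$ under a suitable coupling, of a uniform unit vector conditioned on $\mu(x)=p$. The time is $\poly(L,\log(1/\varepsilon),1/\delta)$.
\item[(c)] For any $p\in\cP$, find a unit vector with $\|\mu(x)-p\|\le\varepsilon$, with probability at least $3/4$, in time $\poly(L,\log(1/\varepsilon))$. Deciding whether $p\in\cP$ is in $\mathrm{RP}$.
\end{enumerate}
\end{main}

No separation of the eigenvalues of $p$ is assumed. The table below compares these guarantees with earlier ones.
\begin{center}
\begin{tabular}{l|ll}
Task & Earlier work & This paper\\\hline
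Density & tori \cite{DFK}, fixed groups \cite{CDKW} & $\poly(L,1/\delta)$, all groups\\
Sampling & toric quotients \cite{CS,FS} & $\poly(L,\log(1/\varepsilon),1/\delta)$, all groups\\
Finding $x$ & polynomial in $1/\varepsilon$ \cite{Scaling,NCO} & $\poly(L,\log(1/\varepsilon))$\\
Membership & $\mathrm{NP}\cap\mathrm{coNP}$ \cite{BCMW} & $\mathrm{RP}$
\end{tabular}
\end{center}

Several tools have clear precedents. Guo, Phong, Song and Sturm \cite{GPSS} derive Sobolev inequalities from auxiliary Monge--Amp\`ere equations, and we use Berman's approximation of envelopes \cite{Berman}. Our resolvent bound is of Kipnis--Varadhan type \cite{KV}, our rounding procedure follows the determinant argument of \cite{Khachiyan}, and our chain is a variant of the proximal sampler \cite{LST}.

Section~\ref{s:back} collects background and defines the local norm. Sections~\ref{s:poin} and~\ref{s:chain} answer the two questions above, and Section~\ref{s:anneal} deduces the Main Result by annealing. We describe algorithms in real arithmetic and treat rounding errors in Appendix~\ref{s:bits}.

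\subsection{Notation}
We write $\fg=\fk\oplus\fp$ and $G=K\exp\fp$. The invariant inner product on $\fg$ comes from the Killing form on the semisimple part and makes the given basis of the center orthonormal. The adjoint action is written $kY$. For $A\succeq0$ we set $\|w\|_A^2=\ip w{Aw}$, and for any operator $\re A=(A+A^H)/2$. Given a size parameter $s\ge2$, the relation $a\lesssim b$ means $a\le s^Cb$. Here and below, $C$ is an absolute constant that may change between occurrences. We abbreviate plurisubharmonic to psh.

\section{Background}\label{s:back}
We use three known facts.
\begin{enumerate}
\item[(F1)] Every facet of $\cP$ lies in a wall or in an affine hyperplane spanned by weights \cite{VW,BCMW}. So a rational $p\in\fa_+$ is either on the boundary of $\cP$ or at distance at least $2^{-\poly(L)}$ from it.
\item[(F2)] The function $F^{1/N}$ is concave on the interior of $\cP$. Indeed, by Okounkov \cite{Okounkov}, $F/\prod_{\alpha>0}\alpha$ is proportional to the volume of the fibers of a linear projection of a convex body, and the fiber dimension plus the number of positive roots is less than $N$.
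\item[(F3)] Let $(\cM,\omega)$ be a compact K\"ahler orbifold of dimension $n$ and let $h$ be smooth. For each $j>0$ the equation $(\omega+\ddb\chi)^n=e^{h+j\chi}\omega^n$ has a smooth solution with $\omega+\ddb\chi>0$. The same holds for $j=0$ if $\int e^h\omega^n=\int\omega^n$. This is the Aubin--Yau theorem \cite{Yau}; see \cite{Faulk} for orbifolds.
\end{enumerate}

\subsection{Regular Levels}
Until Section~\ref{s:anneal}, let $K\subseteq U(V)$ contain the scalars. Fix $\theta$ in the open chamber with $\ip\theta I=1$, put $O=K\theta$, and assume that the \emph{level}
\[
Z=\{v:\mu(v)\in O\}
\]
is nonempty. It consists of unit vectors. Let $\pi$ be the probability measure on $Z$ proportional to $\delta(\mu(v)-\xi)\,dv\,d\xi$, where $d\xi$ is the invariant measure on $O$.

Order the simple roots so that the \emph{gaps} $\gamma_i=\alpha_i(\theta)$ satisfy $\gamma_1\ge\dots\ge\gamma_r>0$, and let $H_i$ be the fundamental coweights. For $\xi=k\theta$ put $h_i=kH_i$. Then $\xi=\theta_c+\sum\gamma_ih_i$ with $\theta_c$ central. We embed $V\times O$ in $\cH=V\oplus\fg^r$ by
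\[
u(v,\xi)=(v,\sqrt{\gamma_1}\,h_1,\dots,\sqrt{\gamma_r}\,h_r),
\]
and identify $v\in Z$ with $(v,\mu(v))$. We say that the level has \emph{size $s$} if $\dim\cH\le s$, $\gamma_r\ge2^{-s}$, and
\begin{equation}\label{e:size}
\|Yu\|\ge2^{-s}\|Y\|\quad\text{and}\quad\|Y\|_{\cH\to\cH}\le2^s\|Y\|\qquad(Y\in\fp,\ v\in Z).
\end{equation}
We may always increase $s$. Note that $\gamma_1\lesssim1$, since coroots act on $V$ with eigenvalues at most $\dim V$.

\begin{lem}\label{l:size}
If $\theta$ is at distance at least $\kappa\in(0,1)$ from all walls and all proper subspaces spanned by weights, then the level has size $\poly(L,\log(1/\kappa))$.
\end{lem}
\begin{proof}
Assume $\mu(v)=\theta$, $\|Y\|=1$ and $\|Yu\|=\sigma$. The last $r$ blocks of $Yu$ show that $Y$ is within $2^{\poly(L)}\sigma/\sqrt\kappa$ of some $Y'\in\fa$. We may assume $\|Y'\|\ge1/2$, and we have $\|Y'v\|\le2^{\poly(L)}\sigma/\sqrt\kappa$. The weights $\beta$ are integer vectors, so those with $|\beta(Y')|\le2^{-\poly(L)}$ span a proper subspace. The remaining ones satisfy $\sum\|v_\beta\|^2\le2^{\poly(L)}\sigma^2/\kappa$. Since $\theta=\sum_\beta\|v_\beta\|^2\beta$, we get $\sigma\ge2^{-\poly(L)}\kappa$.
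\end{proof}

By \eqref{e:size}, stabilizers on $Z$ are finite. Hence $\cM=Z/K$ is a compact connected K\"ahler orbifold, and $\pi$ projects to its normalized volume \cite{DH,GS,Kirwan,Sjamaar}. We need a potential for its K\"ahler form $\omega$.

Let $e_i$ be a unit vector in the top exterior power of $\bigoplus_{\alpha(H_i)<0}\fg_\alpha$. Its weight is $-c_iH_i$ for some $c_i\in[1/12,1/2]$. On $V\times G$ define
\[
\cU(v,g)=\|v\|^2+\sum_i\frac{\gamma_i}{c_i}\log\|ge_i\|^2,\qquad
c(v,g)=\inf_{k\in K,\,Y\in\fp}\big[\cU(ke^Yv,ke^Yg)-2\ip{\theta_c}Y\big].
\]
The function $\cU$ is a potential for a K\"ahler metric on $V\times O$ with moment map $\mu(v)-\xi$. At $\xi\in O$, the direction generated by $X\in\fk$ has squared length $\frac12\ip X{|\ad\xi|X}$.

By Kempf--Ness theory \cite{Sjamaar}, $c\le\cU$, with equality when $g\in K$ and $\mu(v)=g\theta$. Over the open set $GZ\subseteq V\times O$ the function $c$ is smooth and $\ddb c=q^*\omega$, where $q$ is the holomorphic quotient map to $\cM$. Elsewhere $c=-\infty$, because $\mu$ is proper. As $c$ is upper semicontinuous, it follows that
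\begin{equation}\label{e:psh}
ac+\chi\circ q\ \text{ is psh on all of }V\times G\text{ whenever }a>0\text{ and }a\omega+\ddb\chi\ge0 .
\end{equation}
We also have $c(\lambda v,g)=c(v,g)+\log|\lambda|^2$ for scalars $\lambda$.

\subsection{Flags, One Gap at a Time}
Fix $\xi\in O$. Let $\fl_i$ be the centralizer of $h_1,\dots,h_i$, with $\fl_0=\fg$, and let $Q_i$ be the orthogonal projector onto $\fl_{i-1}\ominus\fl_i$. A tangent vector to $V\times O$ is a pair $\zeta=(w,X)$, where $X=\sum X_i$ and $X_i\in Q_i\fk$. For any $X_j\in\fl_{j-1}$ we put
\[
g_i=e^{X_1}\cdots e^{X_i},\qquad\text{so that}\qquad g_rh_i=g_ih_i .
\]

\begin{lem}\label{l:flag}
Let $\xi'\in O$ and $\epsilon_j=\sum_{i\le j}\|h_i'-h_i\|$. There are $X_j\in\fk\cap\fl_{j-1}$ with $\|X_j\|\lesssim\epsilon_j$ and $g_r\xi=\xi'$.
\end{lem}
\begin{proof}
Work in the adjoint group, whose diameter is $\lesssim1$. Put $S=h_1+\dots+h_j$ and define $S'$ likewise. We claim that $S'=k_jS$ for some $k_j$ at distance $\lesssim\epsilon_j$ from the identity. This is clear unless $\epsilon_j\le s^{-C}$. The nonzero eigenvalues of $\ad S$ are integers, so in that case the implicit function theorem gives a small rotation taking $S'$ into $\fl_j$. The result is conjugate to $S$, commutes with it and is close to it, so by integrality it equals $S$.

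Now $k_jh_i=h'_i$ for $i\le j$. With $k_0=1$, the element $k_{j-1}^{-1}k_j$ lies in the connected centralizer of $h_1,\dots,h_{j-1}$. A shortest logarithm $X_j$ can be chosen in any maximal torus containing this element, and hence in $\fl_{j-1}$.
\end{proof}

\subsection{The Local Norm}
Put $\ell=30s$ and $\Lambda=2^\ell$. A measure $m$ on $K$ of mass at most $\Lambda$ defines a \emph{Dirichlet operator} on $\cH$,
\[
D=\int(I-\re k)\,dm(k),\qquad\|z\|_D^2=\frac12\int\|kz-z\|^2dm(k).
\]
We always write $\Delta=\Delta_0+D$, where $\Delta_0$ is the scalar $1$ on $V$ and the scalar $1+1/\gamma_i$ on the $i$-th copy of $\fg$. For a tangent vector $\zeta$ at $v\in Z$, the \emph{local norm} is
\begin{equation}
|\zeta|_v=\sup\{\|du(\zeta)\|_\Delta:\ \|u\|_D\le1\}.
\end{equation}
Rescaling $m$ shows that $\|du(\zeta)\|_\Delta^2\le(1+\|u\|_D^2)|\zeta|_v^2$ for every $D$.

For $z$ in $\fg$, or in $\mathrm{End}(\fg)$ with the Frobenius norm, define
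\[
N_i(z)=\|z\|+\Big(\gamma_i\int\|kz-z\|^2dm\Big)^{1/2}.
\]
For $i\le j$ we have $N_j(z)\le N_i(z)$ and $N_i(\gamma_jz/\gamma_i)\le N_j(z)$. Brackets, products and evaluations satisfy the Leibniz bound
\begin{equation}\label{e:leib}
N_i(zz')\lesssim N_i(z)\|z'\|+\|z\|N_i(z'),
\end{equation}
with constant one for products of operators.

\begin{lem}\label{l:calc}
Suppose $\|u\|_D\lesssim1$. Then $N_i\lesssim1$ on each of
\[
h_1,\dots,h_i,\qquad Q_i,\qquad(\ad h_i)^{-1}Q_i,\qquad\gamma_i(\ad\xi)^{-1}Q_i,\qquad\gamma_i|\ad\xi|^{-1}Q_i .
\]
Moreover, $\|du(w,X)\|_\Delta$ and $\|w\|_\Delta+\sum_iN_i(X_i)$ agree up to a factor $s^C$.
\end{lem}
\begin{proof}
The bound for $h_1,\dots,h_i$ restates the hypothesis. For Hermitian operators we have $\|f(A)-f(B)\|_F\le\mathrm{Lip}(f)\|A-B\|_F$, so bounded Lipschitz functions preserve the property $N_i\lesssim1$. The projector onto $\fl_i$ is $(1-|\ad(h_1+\dots+h_i)|)_+$, which handles $Q_i$. On the range of $Q_i$, both $\ad h_i$ and $\gamma_i^{-1}\ad\xi=\sum_{j\ge i}(\gamma_j/\gamma_i)\ad h_j$ have eigenvalues of modulus at least one. Applying $t/\max(1,t^2)$ or its absolute value gives the three inverses. The last claim follows from $[X,h_i]=\sum_{j\le i}[X_j,h_i]$ and $X_i=-(\ad h_i)^{-1}Q_i[X,h_i]$.
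\end{proof}

\section{A Poincar\'e Inequality on the Quotient}\label{s:poin}
We now show that a level has no bottlenecks in the local norm. The plan is to construct a vector field with almost prescribed divergence, and then to bound it at points where its potential is touched from above.

\subsection{Preliminaries}
The first ingredient turns bounds on circular means into bounds on gradients.

\begin{lem}\label{l:sub}
\begin{enumerate}
\item[(i)] Let $h$ be subharmonic on $\C$ with $h(0)=0$. Suppose its mean over $|z|=t$ is at most $At^2$ for all $t$, and $h(z)\le B\log|z|^2+O(1)$ at infinity. Then $h(z)\le7\sqrt{AB}\,|z|$.
\item[(ii)] Let $f$ be psh on $\C^n$ and smooth near $z_0$ and $z_1$. Suppose that for $i=0,1$ and all $y$, the mean of $f(z_i+e^{\sqrt{-1}t}y)$ over $t$ is at most $f(z_i)+\|y\|^2$, and $f(z_i+y)\le f(z_i)+1+\|y\|$. Then, with $\rho=\|z_0-z_1\|$,
\[
\|\nabla f(z_0)-\nabla f(z_1)\|\le C\rho\log(e+1/\rho).
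\]
\end{enumerate}
\end{lem}
\begin{proof}
(i) Let $\nu$ be the Riesz measure of $h$ and $\nu(t)$ its mass in the disc of radius $t$. Jensen's formula gives $\nu(t)\le\min(6At^2,2B)$. By Hadamard's representation \cite[Chapter 4]{HK},
\[
h(z)=\int\log|1-z/w|\,d\nu(w)\le|z|\int_0^\infty\nu(t)t^{-2}dt\le7\sqrt{AB}\,|z|.
\]

(ii) Restrict $f$ to a complex line through $z_i$. Now $\nu(t)\le\min(6t^2,1+3t)$, and the restriction is an affine function plus $\int(\log|1-z/w|+\re(z/w))\,d\nu(w)$. The integrand is at most $\min(|z/w|^2/2,\,2|z/w|)$. Therefore
\[
f(z_i+y)\le T_i(z_i+y)+C\|y\|^2\log(e+1/\|y\|),
\]
where $T_i$ is the tangent affine function at $z_i$.

Let $b=\|\nabla(T_0-T_1)\|$. After possibly swapping the points, $(T_0-T_1)(z_0)\ge-b\rho/2$. Apply the sub-mean inequality on the circle of radius $\rho$ about $z_0$, in the complex direction of $\nabla(T_0-T_1)$. On this circle $f\le\min(T_0,T_1)+C\rho^2\log(e+1/\rho)$. So the mean of $(T_0-T_1)_+$ is at most $C\rho^2\log(e+1/\rho)$. It is also at least $b\rho/10$.
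\end{proof}

\subsection{Contact Points}
Assume $n=\dim_\C\cM>0$; otherwise invariant functions are constant and there is nothing to prove. Fix a smooth $f:\cM\to[0,1]$ and $t\in(0,1]$, and put $f_t=tf-\log\E e^{tf}$. By (F3) there is a smooth $\chi$ with
\[
\omega_\chi=\omega+\ddb\chi>0,\qquad\omega_\chi^n=e^{f_t}\omega^n .
\]
Since $\lambda-1\ge\log\lambda$ for each eigenvalue $\lambda$ of $\omega_\chi$ relative to $\omega$,
\begin{equation}\label{e:lap}
\tr_\omega\ddb\chi\ge f_t .
\end{equation}
The function $\psi=c+\chi\circ q$ is psh by \eqref{e:psh}.

\begin{lem}\label{l:contact}
For $0<a\le1/2$ there is a set $C_a\subseteq\cM$ with $\pi(C_a)\ge1-2at^2$ and the following property. Take a holomorphic disc in $V\times G$ whose center $(v,g)$ has $g\in K$, has $\mu(v)=g\theta$, and projects to $C_a$. Then, with means taken over the boundary circle,
\begin{equation}\label{e:mean}
a\big(\operatorname{mean}\psi-\psi(v,g)\big)\le\operatorname{mean}\cU-\cU(v,g).
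\end{equation}
\end{lem}
\begin{proof}
Put $b=a/(1-a)$. For each integer $j\ge1$, use (F3) to solve
\[
((1-a)\omega+\ddb P_j)^n=(1-a)^ne^{j(P_j+a\chi)-bf_t}\omega^n .
\]
At a maximum of $P_j+a\chi$ we have $0<(1-a)\omega+\ddb P_j\le\omega-a\omega_\chi$. By the AM--GM inequality and \eqref{e:lap}, the left side of the equation is there at most $(1-a-af_t/n)^n\omega^n\le(1-a)^ne^{-bf_t}\omega^n$. Hence $P_j+a\chi\le0$ everywhere.

Let $C_a$ be the set where $\limsup_j(P_j+a\chi)=0$. Integrating the equation and using Fatou's lemma gives $\int_{C_a}e^{-bf_t}d\pi\ge1$. Hoeffding's lemma gives $\E f_t\ge-t^2/8$ and $\E e^{-bf_t}\le e^{bt^2/4}\le1+bt^2/3$. Since $e^{-bf_t}\ge1/e$, the complement of $C_a$ has measure at most $bt^2\le2at^2$.

Finally, $\psi_j=(1-a)c+P_j\circ q$ is psh and $a\psi+\psi_j\le\cU$. At the center of the disc the difference between the two sides tends to zero along a subsequence. The sub-mean inequality for $\psi_j$ gives \eqref{e:mean}.
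\end{proof}

The exceptional set has measure of order $t^2$, while the divergence in \eqref{e:lap} has order $t$. This difference will let us discard it. Below, $\nabla\chi$ is the horizontal lift to $Z$ of the gradient of $\chi$.

\begin{lem}\label{l:grad}
Over $C_a$ we have $|\nabla\chi|_v\lesssim\min(1/a,\sqrt{\Lambda/a})$.
\end{lem}
\begin{proof}
We may assume $\mu(v)=\theta$. The function $\varphi=\psi-\cU$ descends to a $K$-invariant function on $V\times O$. Since $c-\cU$ is maximal along $Z$, we have $d\varphi=d(\chi\circ q)$ there. Write
\[
d\varphi(w,X)=\re\ip{y_0}w+\sum_j\ip{y_j}{X},\qquad y_j\in Q_j\fk .
\]
Then $\nabla\chi$ has components $y_0$ and $2|\ad\xi|^{-1}y_j$.

\emph{Step 1: size.} Apply Lemma~\ref{l:sub}(i) to $a\psi$ on complex lines in $V$ through $v$, with $A=1$ and $B=a$. This gives $\|y_0\|\lesssim a^{-1/2}$. Every point of $\cM$ is represented by a unit vector with moment $\theta$, so it also gives $a(\max\chi-\chi(v))\le14$.

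Next let $E_\alpha$ be a unit positive root vector in the range of $Q_j$. It annihilates $e_i$ for $i<j$. Along the polynomial curve $z\mapsto(v,e^{zE_\alpha})$ we therefore have $0\le\cU-1\lesssim\gamma_j\log(1+|z|^2)$. The same lemma, with $A\lesssim\gamma_j$ and $B\lesssim a\gamma_j$, gives
\begin{equation}\label{e:y}
\|y_j\|\lesssim\gamma_ja^{-1/2}.
\end{equation}
As $D\preceq2\Lambda$, these estimates imply $|\nabla\chi|_v\lesssim\sqrt{\Lambda/a}$.

\emph{Step 2: a flat chart.} Consider the complex space of tuples $z=(w,X_1,\dots,X_r)$ with $X_j\in\fl_{j-1}$, normed by $\|z\|^2=\|w\|^2+\sum\gamma_j\|X_j\|^2$. Take the $X_j$ in the semisimple part of $\fg$. Put
\[
\widetilde\cU(z)=\|v+w\|^2+\sum_i\frac{\gamma_i}{c_i}\log\|g_ie_i\|^2,\qquad
\widetilde\psi(z)=a\big(\varphi(v+w,g_r)+\widetilde\cU(z)\big).
\]
For $j>i$, the element $e^{X_j}$ multiplies $e_i$ by a character. So $\widetilde\psi$ differs from $a\psi(v+w,g_r)$ by a linear function, and is psh.

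Fix $k\in K$ and let $\rho=\|ku-u\|+\Lambda^{-1/2}$. Lemma~\ref{l:flag} gives a point $z_1$ with all $X_j\in\fk$ that represents $(kv,k\theta)$ and has $\|z_1\|\lesssim\rho$. Let $z_0=0$. We verify the hypotheses of Lemma~\ref{l:sub}(ii), up to a factor $s^C$, at both points.

For skew-Hermitian $X$ we have $\|e^{X+X'}\|\le e^{\|X'\|}$. Along a line $z_l+\lambda z'$, the vector $g_ie_i$ is therefore an entire function of $\lambda$ that has unit length at $0$ and norm at most $e^{\tau|\lambda|}$, where $\tau\lesssim\|z'\|/\sqrt{\gamma_i}$. The mean of $\log\|g_ie_i\|^2$ over $|\lambda|=1$ is then at most $C\tau^2$. For small $\tau$ this follows from Jensen's inequality and Cauchy's estimates, and for large $\tau$ it is immediate. With \eqref{e:mean}, this proves the hypothesis on means.

Homogeneity of $c$ gives $(c-\cU)(v',g)\le1+\log\|v'\|^2-\|v'\|^2$. Together with $a(\max\chi-\chi(v))\le14$ and $\gamma_i\tau\lesssim\|z'\|$, this proves the growth hypothesis. Since $\log\Lambda\lesssim1$, we conclude that
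\begin{equation}\label{e:two}
\|\nabla\widetilde\psi(z_1)-\nabla\widetilde\psi(0)\|\lesssim\rho .
\end{equation}

\emph{Step 3: near invariance.} The $V$-component of \eqref{e:two} gives $\|ky_0-y_0\|\lesssim\rho/a$. For the others, take a unit vector $X\in\fk$ and vary the $j$-th coordinate in the direction $Q_jX$. This variation does not change $\widetilde\cU$. At $z_1$ it moves the flag along an element $X'\in k\fl_{j-1}$ with $\|X'-Q_jX\|\lesssim\rho/\sqrt{\gamma_j}$. Writing $y=\sum_{i\ge1}y_i$, we obtain from \eqref{e:two}
\[
|\ip{y}{Q_jX}-\ip{ky}{X'}|\lesssim\sqrt{\gamma_j}\,\rho/a .
\]
The projector $Q_j'=kQ_jk^{-1}$ satisfies $\|Q'_j-Q_j\|\lesssim\rho/\sqrt{\gamma_j}$. Thus $X'-Q_j'X$ lies in $k\fl_{j-1}$ and has norm $\lesssim\rho/\sqrt{\gamma_j}$. By \eqref{e:y}, the functional $\ip{ky}{\cdot}$ has norm $\lesssim\gamma_j/a$ on that subspace. We may therefore replace $X'$ by $Q_j'X$, which gives $\|ky_j-y_j\|\lesssim\sqrt{\gamma_j}\,\rho/a$.

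If $\|u\|_D\le1$, then $\int\rho^2dm\le6$. Hence $\|y_0\|_\Delta\lesssim1/a$ and $N_j(y_j/\gamma_j)\lesssim1/a$. Lemma~\ref{l:calc} now gives $|\nabla\chi|_v\lesssim1/a$.
\end{proof}

\subsection{The Inequality}
Let $|df|$ denote the norm of $df$ dual to the local norm.

\begin{thm}\label{t:poin}
On a level of size $s$, every smooth $K$-invariant $f:Z\to[0,1]$ satisfies
\[
(\Var f)^2\lesssim(1+\sup|df|)\int|df|\,d\pi .
\]
\end{thm}
\begin{proof}
Multiply \eqref{e:lap} by $f$ and integrate by parts:
\[
t\Var f-\frac{t^2}8\le\E[ff_t]\le-\frac14\int df(\nabla\chi)\,d\pi .
\]
By Lemma~\ref{l:grad}, the set $C_{1/2}$ contributes $\lesssim\int|df|\,d\pi$. Almost every other point lies in $C_{2^{-j-1}}\setminus C_{2^{-j}}$ for some $j\ge1$. These points contribute
\[
\lesssim\sup|df|\sum_{j\ge1}2^{-j}t^2\min\big(2^j,\sqrt{2^j\Lambda}\big)\lesssim t^2\sup|df| .
\]
Choose $t=s^{-C}\Var f/(1+\sup|df|)$.
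\end{proof}

\section{Sampling a Level}\label{s:chain}
We do not compute the local norm itself. It is enough to find one $\Delta$ with $\|u\|_\Delta\lesssim1$ in whose geometry the level is nearly flat. Flatness will follow from the condition
\begin{equation}\label{e:flat}
\|\Delta^{-1/2}Y\Delta^{-1/2}\|_F\le\Gamma\|\Delta^{-1/2}Yu\|\qquad(Y\in\fp),
\end{equation}
where $J=s(\ell+1)+1$ and $\Gamma=20Js^2(\ell+1)$.

\subsection{New Dirichlet Operators from Resolvents}
Given $D$ and $Y\in\fp$, put $A=D-iY$ and
\[
A_\lambda=\lambda A(\lambda+A)^{-1},\qquad R(D,Y)=\frac1{\ell+1}\sum_{j=0}^\ell\re A_{2^j}.
\]

\begin{lem}\label{l:res}
The operator $R=R(D,Y)$ is a Dirichlet operator with $\|R\|\le\|A\|$. It satisfies
\begin{enumerate}
\item[(i)] $\|u\|_R^2\le4(\|u\|_\Delta^2+\|\Delta^{-1/2}Yu\|^2)$;
\item[(ii)] $\pm Y\preceq(\ell+1)R+2I$, provided $\|A\|^2\le\Lambda$.
\end{enumerate}
\end{lem}
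\begin{proof}
The convex hull of $K$ is closed under products and adjoints. It contains $e^{itY}$, and it contains $e^{-tD}$ by the exponential series. By Trotter's formula it contains $e^{-tA}$, and so also $T_\lambda=\lambda(\lambda+A)^{-1}$. Thus $\re A_\lambda=\lambda(I-\re T_\lambda)$ comes from a measure of mass $\lambda\le\Lambda$. Also $\|A_\lambda\|=\|AT_\lambda\|\le\|A\|$.

For any $w$, put $z=T_\lambda w$ and $z'=w-z$, so that $A_\lambda w=Az=\lambda z'$. Then
\begin{equation}\label{e:energy}
E:=\re\ip w{A_\lambda w}=\lambda\|z'\|^2+\|z\|_D^2 .
\end{equation}
In particular, $\|A_\lambda w\|^2\le\lambda E$ and $\|A_\lambda\|\le\lambda$. The same bounds hold for $A_\lambda^H$.

(i) All operators preserve the blocks of $\cH$, so let $w$ be one block of $u$. If $\lambda$ is at most the value of $\Delta_0$ on this block, then $E\le\lambda\|w\|^2\le\|w\|_\Delta^2$. Otherwise $b=\|(D+\lambda)^{-1/2}Yw\|^2\le\|\Delta^{-1/2}Yw\|^2$. Put $a=\|w\|_D^2$. By \eqref{e:energy}, $\|z'\|_{D+\lambda}^2\le2E+2a$. Since $\re\ip w{iYw}=0$,
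\[
E=\re\ip w{Dz}+\re\ip w{iYz'}\le\sqrt{aE}+\sqrt{2b(E+a)} .
\]
Hence $E\le4(a+b)$.

(ii) The resolvent identity gives $A_{2\lambda}-A_\lambda=A_{2\lambda}A_\lambda/(2\lambda)$. By the bounds following \eqref{e:energy},
\[
|\ip w{(A_{2\lambda}-A_\lambda)w}|\le\tfrac12\re\ip w{(A_{2\lambda}+A_\lambda)w}.
\]
Sum over $\lambda=1,2,\dots,\Lambda/2$, and use $\|A_1\|\le1$ and $\|A-A_\Lambda\|\le\|A\|^2/\Lambda\le1$. This bounds $|\ip w{Aw}|$, and hence $|\ip w{Yw}|$, as claimed.
\end{proof}

\subsection{Rounding}
Algorithm~\ref{a:round} uses Gaussian test directions so that its output depends stably on $u$. They are drawn from the quadratic form
\[
Q_{\Delta,u}(Y)=\|\Delta^{-1/2}Yu\|^2+\Gamma^{-2}\|\Delta^{-1/2}Y\Delta^{-1/2}\|_F^2 .
\]

\begin{algorithm}
\caption{Randomized Rounding (\textbf{ROUND})\\
\textbf{Input:} $u=u(v)$.\\
\textbf{Requires:} $v$ lies in a level of size $s$.\\
\textbf{Output:} $\Delta$ satisfying \eqref{e:flat} with high probability.}\label{a:round}
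\begin{algorithmic}[1]
\State $D=0$
\Loop
\State $\Delta=\Delta_0+D$
\State Draw $Y_1,\dots,Y_s\in\fp$ independently with density proportional to $e^{-Q_{\Delta,u}(Y)/2}$
\State $D=D+\frac1{Js}\sum_iR(D,Y_i)$
\State Draw $\vartheta$ uniformly from $[2,3]$; \textbf{if} $\det(\Delta_0+D)\le\vartheta\det\Delta$ \textbf{then return} $\Delta$
\EndLoop
\end{algorithmic}
\end{algorithm}

\begin{prop}\label{p:round}
\textbf{ROUND} stops within $J$ rounds, and $\E\|u\|_\Delta^2\lesssim1$. Except with probability $\lesssim2^{-s}$, every draw has $Q_{\Delta,u}(Y_i)\le16s^2$, and the output satisfies \eqref{e:flat} and $\|u\|_\Delta\lesssim1$.
\end{prop}
\begin{proof}
During the first $J$ rounds, the measure defining $D$ has mass at most $\Lambda$. So $\det\Delta/\det\Delta_0\le(1+\Lambda)^s\le2^{s(\ell+1)}$. Every round but the last doubles this ratio, which proves termination.

Each value $Q_{\Delta,u}(Y_i)$ is chi-squared with at most $s^2$ degrees of freedom, so it exceeds $16s^2$ with probability at most $2^{-s}$. By Lemma~\ref{l:res}(i), a round multiplies $\|u\|_\Delta^2$ by at most $1+4/J$ and adds at most $\frac4{Js}\sum_iQ_{\Delta,u}(Y_i)$. This gives both bounds on $\|u\|_\Delta$.

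Suppose all these values are at most $16s^2$, and put $B=16s^22^{4s}$. By \eqref{e:size}, $\|Y_i\|_{\cH\to\cH}\le(B\|\Delta\|)^{1/2}$. A round therefore multiplies $\max(B,\|\Delta\|)$ by at most $1+2/J$. So $\|A\|\le15B\le\sqrt\Lambda$ throughout, and Lemma~\ref{l:res}(ii) applies.

If \eqref{e:flat} fails in some round, there is a $Y$ with $Q_{\Delta,u}(Y)=1$ and $\|\Delta^{-1/2}Y\Delta^{-1/2}\|_F\ge\Gamma/\sqrt2$. The component of $Y_i$ along $Y$ is an independent standard Gaussian. Hence $\|\Delta^{-1/2}Y_i\Delta^{-1/2}\|_F\ge\Gamma/4$ with probability at least $1/2$. In that case Lemma~\ref{l:res}(ii) gives a $w$ with $\|w\|_\Delta=1$ and $\|w\|_R^2\ge3Js$. The determinant then grows by a factor of at least four, and the algorithm continues. It stops in such a round only if all $s$ draws miss.
\end{proof}

\subsection{The Markov Chain}
Let $\epsilon=s^{-C}$ be small enough for Proposition~\ref{p:step} below. One step from $v\in Z$ has two parts.
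\begin{enumerate}
\item Run \textbf{ROUND}, and draw $y\in\cH$ with density proportional to $\exp(-\|y-u\|_\Delta^2/2\epsilon^2)$. Let $\Xi$ consist of $y$ and all draws made by \textbf{ROUND}, padded to $J$ rounds by independent draws. Write $P(\Xi|v)$ for its density.
\item Draw the next point from the measure proportional to $P(\Xi|v')\,d\pi(v')$.
\end{enumerate}
This Gibbs sampler is reversible for $\pi$ and commutes with $K$. Note that $\Xi$ determines every operator $\Delta$ in the run, without reference to $v$.

\begin{thm}\label{t:mix}
Start from a $K$-invariant law with density at most $W$ relative to $\pi$. After $\poly(s,W/\delta)$ steps, the law of the chain is within $\delta$ of $\pi$ in total variation.
\end{thm}
\begin{proof}
We first bound the Fisher information of $\Xi$ along a tangent vector $\zeta$. Put $\dot u=du(\zeta)$. The derivative of $Q=Q_{\Delta,u}$ satisfies
\[
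|\dot Q(Y)|\le2\|\Delta^{-1/2}Yu\|\,\|\Delta^{-1/2}Y\Delta^{-1/2}\|\,\|\dot u\|_\Delta\le\Gamma\|\dot u\|_\Delta Q(Y).
\]
So each $Y_i$ contributes at most $s^2\Gamma^2\|\dot u\|_\Delta^2$, while $y$ contributes $\epsilon^{-2}\|\dot u\|_\Delta^2$. The operators $\Delta$ increase during the run. By the chain rule and Proposition~\ref{p:round}, the total information is $\lesssim\E\|\dot u\|_\Delta^2\lesssim|\zeta|_v^2$.

Let $Wf_j$ be the density after $j$ steps, so that $0\le f_j\le1$. With $v\sim\pi$, put $h=\E[f_j(v)|\Xi]$. Then $f_{j+1}=\E[h|v]$. This function is smooth, since all Gaussian covariances involved lie in a fixed compact set of positive definite matrices. The Cram\'er--Rao inequality gives $|df_{j+1}|\lesssim\Var(h|v)^{1/2}$. We also have
\[
\E\Var(h|v)=\Var h-\Var f_{j+1}\le\Var f_j-\Var f_{j+1}.
\]
By Theorem~\ref{t:poin}, $(\Var f_{j+1})^4\lesssim\Var f_j-\Var f_{j+1}$. Summing over $j<T$ gives $(\Var f_T)^4\lesssim1/T$. The total variation distance is at most $W(\Var f_T)^{1/2}$.
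\end{proof}

It remains to carry out the second part of a step.

\begin{prop}\label{p:step}
Suppose the current law has density at most $W$. One step can be simulated in $\poly(s)$ operations with total variation error $\lesssim W2^{-s}$.
\end{prop}
\begin{proof}
Put $\rho=4s\epsilon$. We work on the good event of Proposition~\ref{p:round} and assume $\|y-u\|_\Delta\le\rho$. Parametrize $V\times O$ by $\zeta=(w,X)\mapsto(v+w,g_r\xi)$, and use the Hilbert norm $|\zeta|=\|du(\zeta)\|_\Delta$. Write $u(\zeta)$ for the embedded point. The level is the zero set of
\[
\Phi(\zeta)=\mu(v+w)-g_r\xi ,
\]
which we measure in the norm dual to $Y\mapsto\|\Delta^{-1/2}Yu\|$. We establish three properties of this chart.

\emph{The embedding is nearly linear.} Expand the exponentials and use \eqref{e:leib} and Lemma~\ref{l:calc}. On the ball $|\zeta|\le s^{-C}$, the first two derivatives of $u(\zeta)$ are $\lesssim1$ in the $\Delta$-norm. Whenever $\|X\|\le s^{-C}$ in the ordinary norm, the same expansion gives
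\[
\|u(\zeta)-u-du(\zeta)\|_\Delta\lesssim\|X\|\,|\zeta| .
\]
A point $u'$ with $\|u'-u\|_\Delta\le2\rho$ has $\|h'_i-h_i\|\le2\rho$ for all $i$. By Lemma~\ref{l:flag} and the inverse function theorem, it equals $u(\zeta)$ for some $\zeta$ with $\|X\|\lesssim\rho$. The last display then gives $|\zeta|\le3\rho$.

\emph{The first two derivatives of $\Phi$ are $\lesssim1$.} We use the identity $\ip{[z,h]}Y=\ip z{[Y,h]}$, valid for $z\in\fk$ and $h,Y\in\fp$. With $Z_i=\dot g_ig_i^{-1}$, it gives
\[
\ip{\dot\Phi}Y=2\re\ip{\dot w}{Y(v+w)}-\sum_i\ip{\sqrt{\gamma_i}\,Z_i}{Y\sqrt{\gamma_i}\,g_ih_i}.
\]
This pairs $Yu(\zeta)$ with a vector whose $\Delta$-norm is $\lesssim1$, as is that of its derivative. Condition \eqref{e:flat} bounds the pairing and its derivative by $s^C\|\Delta^{-1/2}Yu\|$.

\emph{The derivative at $0$ has a right inverse of norm $\lesssim1$.} By duality, it suffices to find, for each $Y$ with $\|\Delta^{-1/2}Yu\|=1$, a vector $\zeta$ with $|\zeta|\lesssim1$ and $\ip{d\Phi(\zeta)}Y=1$. Write $\Delta^{-1}Yu=(z_0,\sqrt{\gamma_1}z_1,\dots,\sqrt{\gamma_r}z_r)$. Then $z_i\in\fk$ and $N_i(z_i)\lesssim1$ for $i\ge1$. Take $w=z_0/2$ and
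\[
X_j=\gamma_j(\ad\xi)^{-1}Q_j\sum_{i\ge j}\frac{\gamma_i}{\gamma_j}[z_i,h_i].
\]
Then $[X,\xi]=-\sum\gamma_i[z_i,h_i]$, so the pairing equals one. Lemma~\ref{l:calc} gives $|\zeta|\lesssim1$.

By these properties, the level near $v$ is a graph $\zeta=\tau+\nu(\tau)$ over the kernel of $d\Phi$. Here $\nu(\tau)$ is orthogonal to the kernel, has $|\nu(\tau)|\lesssim|\tau|^2$, and is computed by a contraction. The piece $|\tau|\le3\rho$ contains all points of the level within $\Delta$-distance $\rho$ of $y$.

On this piece, the density of $\pi$ in the coordinate $\tau$ is a ratio of Jacobians, and it is constant up to a factor $1\pm s^C\epsilon$. The same is true of the likelihood of the $Y_i$, since each $\sqrt{Q_{\Delta,u}}$ changes by a factor within $1\pm\Gamma\|u'-u\|_\Delta$. Finally,
\[
\big|\,\|u(\zeta)-y\|_\Delta^2-\|u+du(\tau)-y\|_\Delta^2\big|\lesssim\epsilon^3 .
\]
None of these implied constants depends on $\epsilon$. For $\epsilon$ small enough, the required law on the piece is therefore a Gaussian in $\tau$ times a computable factor in $[1/2,2]$. The piece carries at least half of this Gaussian, so rejection sampling succeeds within $Cs$ trials except with probability $2^{-s}$.

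In stationarity, $(v',\Xi)$ has the same law as $(v,\Xi)$. So the mass that we discard outside the piece has expectation at most $\Pr[\|y-u\|_\Delta>\rho]\le2^{-s}$. For the current law it is at most $W2^{-s}$.
\end{proof}

When we combine these two results we increase $s$ by $C\log(W/\delta)$, so that the simulation errors are negligible. We store a frame $k$ with $\xi=k\theta$ along with $v$. Since the chain commutes with $K$, it is enough to have a starting point whose \emph{orbit} has the right law.

\section{Annealing}\label{s:anneal}
We return to the input $(K,V,p)$ and put $d=\dim\fp$. To obtain a starting point, we add slack variables and then shrink them.

\subsection{Slack Variables}
Let $U=V\oplus V^*$, on which $\fp$ acts faithfully by traceless operators. For an integer $M$, let $K\times U(1)^2$ act on triples
\[
(x,A,z)\in V\oplus\mathrm{End}(U)\oplus\C^M .
\]
Here $K$ acts on $x$ and, by left multiplication, on $A$. The first circle scales $x$ and the second scales $(A,z)$, so the group contains the scalars. Put $t=\|A\|_F^2$ and $\varrho=AA^H/t$, and define $\eta\in\fp$ by $\ip\eta Y=\tr(\varrho Y)$. After rescaling by $\sqrt{1+b}$, the level at $(p,1,b)/(1+b)$ is
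\[
Z_b=\{\|x\|=1,\quad t+\|z\|^2=b,\quad\mu(x)+t\eta\in Kp\}.
\]

Under Lebesgue measure on $A$, the matrix $\varrho$ is uniform among density matrices, and $t$ has density $t^{n-1}$ with $n=4N^2$. Let $\phi$ be the density of $\eta$. The slice $\{\eta=0\}$ passes through the maximally mixed state, which is an interior point. Hence $\phi\le2^{\poly(L)}$ everywhere. On a ball of radius $2^{-\poly(L)}$ about $0$, we have $\phi\ge2^{-\poly(L)}$ and $\log\phi$ is $2^{\poly(L)}$-Lipschitz.

Under the measure $\pi_b$ on $Z_b$, the variable $t$ has density proportional to the integrand of
\begin{equation}\label{e:I}
I(b)=\int_0^b(1-t/b)^{M-1}t^{n-d-1}g(t)\,dt,\qquad g(t)=\E\,\phi\big((\xi-\mu(x))/t\big).
\end{equation}
In the definition of $g$, both $x$ and $\xi\in Kp$ are uniform.

\begin{prop}\label{p:anneal}
Let $p\in\cP$ be rational and $\varepsilon,\delta\in(0,1)$. In time $\poly(L,\log(1/\varepsilon),1/\delta)$ we can choose $M$, a point $p'$ within $\varepsilon$ of $p$, and numbers $b_0>\dots>b_S$ with $b_S\le2\varepsilon$, and do the following for the levels defined by $p'$:
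\begin{enumerate}
\item[(i)] sample an orbit from $\pi_{b_S}$ with total variation error $\delta$;
\item[(ii)] estimate $I(b_S)$ to relative error $\delta$, with probability at least $9/10$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Schedule.} We choose $M$ below. Take $b_0$ to be a large power of two with polynomially many bits. Divide repeatedly by $1+1/M$, stopping in $[\varepsilon/2,\varepsilon]$. This takes polynomially many stages.

Now add $\tau,\tau^2,\dots$ to the successive coordinates of $p$, using the basis of fundamental weights on the semisimple part, and add the next power of $\tau$ to every $b_j$. Each proper subspace spanned by weights of the enlarged representation lies in a hyperplane with integer coefficients at most $2^{\poly(L)}$. Let $1/\tau$ be a sufficiently large integer with polynomially many bits. Then no $(p',1,b_j)$ lies on such a hyperplane or on a wall. By Lemma~\ref{l:size}, all of our levels have polynomial size, provided they are nonempty.

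\emph{Consecutive stages.} Since $p\in\cP$, a small ball about a solution of $\mu(x)=p$ shows that $g(t)\ge2^{-\poly(L,\log(1/\varepsilon))}$ for all $t\ge\varepsilon/16$. In particular, the levels are nonempty. Comparing $[b/2,b]$ with $[b/8,b/4]$ in \eqref{e:I} gives
\[
\pi_b(t>b/2)\le(2/3)^{M-1}2^{\poly(L,\log(1/\varepsilon))}\le2^{-M/4}
\]
for a large enough polynomial $M$. We take $M\ge1/\delta$ as well, so that this probability is negligible.

Let $b'$ follow $b$ in the schedule. For $t\le b/2$, the ratio $((1-t/b')/(1-t/b))^{M-1}$ lies in $[1/e,1]$. Given a sample from $\pi_b$ with $t\le b/2$, keep $(x,A)$ and redraw $z$ uniformly with $\|z\|^2=b'-t$. The result has an invariant law with density at most six relative to $\pi_{b'}$. Theorem~\ref{t:mix} and Proposition~\ref{p:step} turn it into a sample from $\pi_{b'}$, with any inverse polynomial error. Moreover,
\[
\frac{I(b')}{I(b)}=\E_{\pi_b}\Big[\Big(\frac{(1-t/b')_+}{1-t/b}\Big)^{M-1}\Big]\ge\frac16 .
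\]
The variable being averaged lies in $[0,1]$, so polynomially many independent runs estimate $I(b_S)/I(b_0)$.

\emph{First stage.} For $b_0$ large enough, $(\xi-\mu(x))/t$ is exponentially small except with exponentially small probability. Up to exponentially small errors, therefore, $x$ and $\xi$ are uniform and $t/b_0$ has law $\mathrm{Beta}(n-d,M)$. We need only the orbit, so we take $\xi=p'$. The matrix $\varrho$ is uniform on a slice, which is nearly a translate of the convex body $\{\eta=0\}$. We sample that body by \cite{DFK} and translate the sample to satisfy $\mu(x)+t\eta=p'$ exactly. The unitary polar factor of $A$ and the direction of $z$ are uniform.

Likewise, $I(b_0)$ is $\phi(0)b_0^{n-d}B(n-d,M)$ up to an exponentially small relative error, where $B$ is the beta function. The number $\phi(0)$ is an explicit multiple of a ratio of volumes of two convex bodies, which we estimate by \cite{DFK}.
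\end{proof}

\subsection{Volume, Sampling and Membership}
Let $F_0$ be the density of $\mu(x)$ on $\fp$. By Weyl's integration formula, $F(p)$ is an explicit multiple of $F_0(p)\prod_{\alpha>0}\alpha(p)^2$.

\begin{lem}\label{l:near}
Let $p\in\cP$ be rational and generic. There is $B=2^{\poly(L)}$ such that the following holds whenever $\xi\in\fp$ and $\kappa=B\|\xi-p\|\le1/2$. We have $F_0(\xi)=(1\pm\kappa)F_0(p)$. The laws of $x$ given $\mu(x)=\xi$ and given $\mu(x)=p$ can be coupled to lie within $\kappa$ of each other with probability $1-\kappa$.
\end{lem}
\begin{proof}
Apply Lemma~\ref{l:size} to $K\times U(1)$, at all levels within $2^{-\poly(L)}$ of $(p,1)$. For $Y$ in the enlarged Lie algebra, $\|[Y,\mu(x)]\|\le2^{\poly(L)}\|Yx\|$, and so $\|Yu\|\le2^{\poly(L)}\|Yx\|$. It follows that, above a ball about $p$, the derivative of $\mu$ on the unit sphere has smallest singular value at least $2^{-\poly(L)}$. Lift the constant vector field $\xi-p$ through the pseudoinverse of this derivative. The lift and its divergence are at most $2^{\poly(L)}\|\xi-p\|$, and its time-one flow carries one fiber onto the other.
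\end{proof}

\begin{proof}[Proof of the Main Result]
(a) By (F1) and (F2), moving $p$ by $2^{-\poly(L)}\delta$ changes $F(p)$ by a factor within $1\pm\delta$. The perturbation used in Proposition~\ref{p:anneal} therefore lets us assume that $p$ is generic. Now apply that proposition with $\varepsilon=2^{-\poly(L)}\delta$, where $L$ is the new bit length.

The quantity $t^{-d}g(t)$ is the density of $\mu(x)+t\eta-\xi$ at $0$, so it equals $\E F_0(\xi-t\eta)$. For $t\le b_S$ this is $(1\pm\delta)F_0(p)$, by Lemma~\ref{l:near} and the invariance of $F_0$. Hence
\[
I(b_S)=(1\pm\delta)\,F_0(p)\,b_S^{\,n}B(n,M),
\]
and our estimate of $I(b_S)$ gives one of $F(p)$. Rescaling $\delta$ completes the proof.

(b) Sample from $\pi_{b_S}$, with $b_S\le2^{-\poly(L)}\varepsilon\delta$. Use the stored frame to rotate $\xi$ to $p'$, and apply a uniform element of the maximal torus and a uniform phase. Given $t$ and $\eta$, the vector $x$ is then uniform conditioned on $\mu(x)=p'-t\eta$, up to the sampling error. Apply Lemma~\ref{l:near}.

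(c) For any $p\in\cP$, sampling and rotating in the same way gives $\mu(x)=p'-t\eta$. This is within $\varepsilon$ of $p$ once the accuracy in Proposition~\ref{p:anneal} is $2^{-\poly(L)}\varepsilon$.

To decide membership, take $\varepsilon$ below a quarter of the separation in (F1), and run this algorithm with a time limit. Round its output to a nonzero rational vector $x$. Accept only if $\|\mu(x)/\|x\|^2-p\|\le2\varepsilon$, which we check exactly. Members are accepted with probability at least $3/4$. Nonmembers are never accepted, by (F1) and because taking the spectrum is $1$-Lipschitz.
\end{proof}

\section{Conclusion}
We have extended polynomial-time sampling and volume approximation from convex polytopes to the symplectic quotients of arbitrary compact connected groups. In particular, the one-body quantum marginal problem, and the positivity of some stretched Kronecker coefficient, are in RP.

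Several problems remain open:
\begin{enumerate}
\item The deterministic form of the conjecture in \cite{BCMW} is not settled here. Randomness is what keeps our iterates away from nearly singular points of a level.
\item Our exponents are large. A spectral gap in place of Theorem~\ref{t:poin} would improve them, and could make the cost of sampling polylogarithmic in $1/\delta$.
\item We treat the moment polytope of the whole representation. The polytope of the orbit closure of a given vector, which contains the null cone problem, lacks the flat ambient geometry used in Lemma~\ref{l:grad}.
\end{enumerate}

\appendix
\section{Finite Precision}\label{s:bits}
We couple a real-arithmetic run with a finite-precision run driven by the same random variables. Let $s$ be a polynomial bound on the sizes of all levels and on the number of steps, so that an event of probability $\poly(s)2^{-s}$ is negligible.

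Outside the failure events already counted and a further negligible event, every operation is $2^{\poly(s)}$-Lipschitz on a $2^{-\poly(s)}$-neighborhood of its exact argument. Each can also be evaluated to $B$ bits in time $\poly(s,B)$. The operations are of three kinds.
\begin{enumerate}
\item Inverses, square roots and determinants are applied to $\Delta$, to $\lambda+A$, to the forms $Q_{\Delta,u}$ and to the Jacobians in Proposition~\ref{p:step}. All of these have singular values between $2^{-\poly(s)}$ and $2^{\poly(s)}$.
\item Exponentials have arguments of polynomial norm, apart from the final torus element in (b), whose exponent has norm $2^{\poly(s)}$ and is handled by repeated squaring. The graph $\nu$ is the fixed point of a map with contraction factor at most $1/2$.
\item Normalizations and polar factors are applied to Gaussian vectors and matrices, and one square root is applied to $\varrho$. Their arguments are at least $2^{-\poly(s)}$ from singular except with negligible probability.
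\end{enumerate}
The same formulas make sense at points slightly off a level, so the approximate run need not satisfy the constraints exactly.

The branches are the determinant test in \textbf{ROUND}, the tests in rejection sampling, and the test $t\le b/2$. Each compares two quantities whose difference has density at most $2^{\poly(s)}$ near zero, conditionally on the past or, for the last test, under $\pi_b$. This is the reason for randomizing $\vartheta$. Except with negligible probability, no comparison is within $2^{-\poly(s)}$ of a tie.

There are polynomially many operations, so errors grow by a total factor of $2^{\poly(s)}$. With $\poly(s)+\log(1/\varepsilon)$ bits, the two runs take the same branches and their outputs agree to within $\varepsilon$.
\end{document}
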